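\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,booktabs,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
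\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ol}{\overline}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\cEnd}{\mathcal{E}nd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[The Tate conjecture for products]{The Tate conjecture for products of abelian varieties of dimension at most five}
\author{Claude}
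\date{Autonomous unpublished manuscript}

\begin{abstract}
Over finitely generated fields of characteristic $p$, we prove the Tate conjecture for abelian varieties of any dimension whose simple factors are CM or of dimension at most five, provided that no two factors form one of three explicit kinds of pairs. Each such pair involves a non-CM fourfold or fivefold of type IV. We also prove the conjecture for abelian sixfolds outside two explicit classes. The new cycles come from a normal function, extracted from Markman's sheaves, which we restrict to complete curves inside an isogeny class. The same construction shows that Zarhin's minuscule weights conjecture fails in dimension five.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a finitely generated field $L$ of characteristic $p>0$, an abelian variety $A/L$, and a prime $l\ne p$. The Tate conjecture asks that classes of algebraic cycles span
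\[
H^{2i}(A_{\ol L},\bQ_l(i))^{\Gal(\ol L/L)}
\]
for every $i$. Broe and Jiang proved it for $\dim A=4$ \cite[Theorem 1.1]{BJ}. We replace the bound on $\dim A$ by a bound on the non-CM simple factors of $A$.

The words \emph{simple}, \emph{CM}, \emph{isogenous} and \emph{endomorphism} always refer to $\ol L$. If an imaginary quadratic field in which $p$ splits acts on $X$, then $X[p^\infty]$ splits into two factors up to isogeny. Their dimensions form the \emph{signature} of $X$.

\begin{defn}
A pair $(X,Y)$ of non-isogenous simple abelian varieties is \textbf{obstructed} in the following cases.
\begin{enumerate}
\item[(O1)] $X$ is a fourfold and $\End^0(X)$ is a quartic CM field $E$. Moreover, either $Y$ is a fourfold of type III, or the Galois closures of $E$ and of the centre of $\End^0(Y)$ are not linearly disjoint.
\item[(O2)] $X$ is a fivefold, $\End^0(X)$ is an imaginary quadratic field $K$ in which $p$ splits, the signature is $(1,4)$, and $K$ embeds in the centre of $\End^0(Y)$.
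\item[(O3)] $X$ and $Y$ are fourfolds of $p$-rank $2$, their endomorphism algebras are the same imaginary quadratic field, $p$ splits in it, and both signatures are $(1,3)$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:A}
Suppose that every simple factor of $A$ is CM or has dimension at most $5$, and that no two simple factors form an obstructed pair. Then $A$ satisfies the Tate conjecture in every codimension.
\end{theorem}

The prime $p$, the number of factors and their multiplicities are arbitrary. The Galois representations of the factors need not be independent.

\begin{corollary}\label{cor:A}
The Tate conjecture holds over $L$ for
\begin{enumerate}
\item every product of CM abelian varieties, abelian varieties of dimension at most $3$, and simple fourfolds and fivefolds that are not of type IV;
\item every power of an abelian variety of dimension at most $5$.
\end{enumerate}
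\end{corollary}

\begin{theorem}\label{thm:B}
An abelian sixfold $A/L$ satisfies the Tate conjecture, except possibly when
\begin{enumerate}
\item[(a)] $A$ is simple, non-CM, and of type III or IV; or
\item[(b)] $A$ is isogenous to the product of a CM surface and a fourfold whose endomorphism algebra is a quartic CM field.
\end{enumerate}
\end{theorem}

\subsection*{Prior work on the Tate and Hodge conjectures}
The case of divisors is due to Tate, Zarhin and Mori. Markman \cite{Ma} proved that Weil classes are algebraic on complex abelian sixfolds of discriminant $-1$, and deduced the Hodge conjecture for abelian fourfolds. Over finite fields, Broe \cite{Br} then treated fourfolds, and Li \cite{Li1,Li2} treated fivefolds and powers of fourfolds. OpenAI \cite{O1} proved the Hodge conjecture for CM abelian varieties. By work of Milne, this gives the Tate conjecture for all abelian varieties over finite fields; see the report \cite{Mi26}. Over function fields, the closest earlier result is \cite{BJ}.

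In characteristic zero, \cite{O2} treats Hodge classes on powers of abelian varieties of small dimension with an imaginary quadratic action. Results on Weil eightfolds and on Kuga--Satake correspondences were announced in \cite{O3,O4}. We have not confirmed the status of these two announcements, and we do not use them. The recent preprints on which our proofs depend are \cite{Ma}, \cite{O1}, and one lifting theorem from \cite{BJ}.

\subsection{Cycles from families inside an isogeny class}
In \cite{BJ}, exceptional Tate classes are shown to be algebraic by reducing Weil classes modulo $p$. For products we need a second source of cycles.

Let $B$ be a Weil sixfold of discriminant $-1$ for the field $K$. Markman's sheaves are built from a curve of genus three. Their Chern characters remember its Ceresa cycle, and so define a nonzero normal function with values in $\ext^3_KH^1(B)$. (Keast and Kerr \cite{KK} obtained such a normal function for $K=\bQ(\sqrt{-3})$ from Prym varieties.) We show that its square pushes forward to a nonzero multiple of the class of the Hodge bundle. It is therefore nontrivial over every complete curve in the moduli space.

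In characteristic $p$ a complete curve can lie in a single isogeny class, as in Moret-Bailly's pencils. The normal function then gives families of cycles on a fixed $B$, and these identify $\ext^3_Kh^1(B)(1)$ with $h^1$ of an abelian variety (Theorem \ref{thm:G}).

\subsection{The role of $p$-adic monodromy}
Following \cite{BJ}, we exclude small monodromy groups by viewing their Lie algebras as isocrystals. For fourfolds of Mumford type we also use the crystalline Lie algebra to build an auxiliary sixfold. This rests on a rationality statement at a supersingular point, proved by a finiteness argument modelled on those of Tate and Kisin \cite{Kis}. Xia \cite{Xia} earlier related such fourfolds to Shimura curves under additional hypotheses.

\subsection{An example}
\begin{example}\label{ex}
Let $X$ be the generic abelian surface of $p$-rank one and let $C$ be a supersingular elliptic curve. Corollary \ref{cor:Z} gives a fivefold $Y$ with
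\[
h^1(Y)\simeq h^2_{\rm prim}(X)\otimes h^1(C)(1).
\]
The varieties $X,Y,C$ are simple and pairwise non-isogenous, but $H^2(X)\otimes H^1(Y)\otimes H^1(C)$ contains Tate classes. So a statement about products does not follow formally from statements about powers of the factors.

The derived monodromy group of $Y$ is $\SO_5$, acting through its vector representation, which is not minuscule. Hence the bound $4$ in the theorem of \cite{BJ} on Zarhin's minuscule weights conjecture is optimal. The smallest counterexamples recorded there are B\"ultel's sixfolds.
\end{example}

\subsection{What is not proved}
We do not reach the Tate conjecture for all abelian varieties over $L$. In particular, we leave open the obstructed pairs in general and cases (a) and (b) of Theorem \ref{thm:B}. Remark \ref{rem:nogo} shows that our construction has no analogue for other discriminants. We prove no new case in characteristic zero.

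\subsection*{Organization of the paper}
Section 2 collects the inputs. Section 3 classifies monodromy groups, and Section 4 treats determinants. Sections 5 and 6 construct the new cycles. Section 7 deals with Mumford type, and Section 8 proves the theorems above.

\section{Preliminaries}

We write $\bF=\ol\bF_p$ and denote Witt vectors by $\bW(-)$. The letter $\Omega$ denotes an algebraically closed field of characteristic $p$ and of cardinality at most that of $\bC$, and we fix an isomorphism $\ol{\bW(\Omega)[1/p]}\simeq\bC$. The letter $K$ denotes an imaginary quadratic field, and $C$ a supersingular elliptic curve.

\subsection{Motives}
\begin{theorem}[\cite{O1}, with \cite{Mi99b,Mi02}]\label{thm:input}
The Tate conjecture holds for abelian varieties over finite fields. On abelian varieties over $\Omega$, numerical and $l$-adic homological equivalence coincide.
\end{theorem}

By a \emph{motive} we mean a numerical motive with rational coefficients in the category generated by abelian varieties over $\Omega$. This category is semisimple and Tannakian, and $l$-adic cohomology is a fibre functor on it. A motive is \emph{constant} if it lies in the subcategory generated by CM abelian varieties, or equivalently by abelian varieties over $\bF$. It is an \emph{$h^1$-motive} if it is isomorphic to $h^1(J)$ for an abelian variety $J$. Summands of $h^1$-motives are $h^1$-motives.

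Put $V=H^1(A_{\ol L},\ol\bQ_l)$. Let $M=M(A)\subset\GL(V)$ be the Tannakian group of $h^1(A_{\ol L})$. Let $G=G(A)\subset M$ be the connected $l$-adic monodromy group, which contains the homotheties. Write $D=D(A)$ for its derived group and $\fd$ for the Lie algebra of $D$.

The invariants of $M$ are spanned by algebraic classes. So the Tate conjecture holds for all powers of $A$ if $G=M$. Call a character of $M$ \emph{constant} if it occurs in a constant motive. These characters form a group, and by Theorem \ref{thm:input},
\begin{equation}\label{eq:const}
\text{a constant character of $M$ that is trivial on $G$ is trivial.}
\end{equation}

\subsection{Weil classes}
When $K$ acts on $X$, we use polarizations whose Rosati involution is conjugation on $K$. They give hermitian forms on the Tate modules, and on $H_1(X,\bQ)$ if $X$ is complex. Determinants of these forms are taken modulo norms. The $K$-linear exterior power $\ext_K^ih^1(X)$ is a summand of $h^i(X)$.

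A \emph{split Weil sixfold} is a polarized complex sixfold with a $K$-action of signature $(3,3)$ and determinant $-1$.

\begin{theorem}[{\cite[Theorem 1.5.1]{Ma}}]\label{thm:Markman}
If $B$ is a split Weil sixfold, then $\ext^6_KH^1(B,\bQ)$ consists of algebraic classes.
\end{theorem}

Let $F$ be an \'etale algebra of degree $e$ over $\bQ$ or $\bQ_l$. Let $h$ be a hermitian form of rank two over $F\otimes K$. Then $\SU(h)=\SL_1(\Delta)$ for the quaternion algebra $\Delta=(F\otimes K,-\det h)$. The trace of $h$ down to $K$ has determinant $\delta=N_F(\det h)$, up to a square. The projection formula gives an equality of Brauer classes
\begin{equation}\label{eq:cor}
\Cor\Delta=(K,(-1)^e\delta).
\end{equation}

\subsection{Monodromy and slopes}
Spread $A$ out over a smooth geometrically connected variety $U$ over a finite field. After a finite cover, the monodromy groups $G_u$ are connected and reductive for all primes $u$. For $u=p$ we use the overconvergent $F$-isocrystal of $A$. We need four facts.

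\smallskip\noindent\textbf{(M1)} Homomorphisms of abelian varieties satisfy the Tate conjecture (Tate, Zarhin, Mori; see \cite[XII.2.5]{MB}). Suppose that $A$ is simple, and that $\End^0(A)$ has centre $E$ of degree $e$ and index $m$. Then
\[
V=\bigoplus_{\sigma:E\to\ol\bQ}W_\sigma^{\oplus m},\qquad \dim W_\sigma=n,\qquad emn=2\dim A,
\]
where the $W_\sigma$ are irreducible and pairwise non-isomorphic. They are symplectic in types I and II and orthogonal in type III, and in these types $G=\bG_m\cdot D$. In type IV, $W_{\bar\sigma}=W_\sigma^\vee(-1)$. The group $M$ preserves this decomposition and these pairings up to the multiplier \cite{Mi99a}. The variety $A$ is CM exactly when $n=1$.

\smallskip\noindent\textbf{(M2)} For a dense set of closed points $x\in U$, a power of the Frobenius of $A_x$ generates a $\bQ$-torus $T$ that is a maximal torus in every $G_u$. We identify $X^*(T)$ with the group generated by the eigenvalues of that power. The root datum on $X^*(T)$ is independent of $u$ and of the embedding $\ol\bQ\to\ol\bQ_u$. This is contained in \cite[Theorems 1.2.1 and 1.2.2]{DA} and their proofs: companions preserve irreducibility and Frobenius eigenvalues, and the irreducible characters determine the root datum. In particular, $\Gal(\ol\bQ/\bQ)$ permutes the simple ideals of $\fd$. It also permutes the characters of the $W_\sigma$, through its action on $\sigma$.

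\smallskip\noindent\textbf{(M3)} Take $x$ in the open Newton stratum and fix a $p$-adic place of $\ol\bQ$. Let $\nu:X^*(T)\to\bQ$ be the slope, so that $V$ has slopes in $[0,1]$. By Kronecker's theorem, a character of weight zero is trivial if all its conjugates have slope zero. Hence every nonempty Galois-stable set of roots contains a root of nonzero slope. Also, suppose that $\chi\neq1$ has weight zero and that Galois acts on it through the quadratic character of $K$. Then $\nu(\chi)\ne0$, and $p$ splits in $K$ because the decomposition group preserves $\nu$.

\smallskip\noindent\textbf{(M4)} In an isocrystal, a slope times its multiplicity is an integer. This applies to every Galois-stable ideal of $\fd$. Indeed, the derived Lie algebra of $G_p$ is an $F$-isocrystal with $\bQ_p$-coefficients, and $\Gal(\ol\bQ_p/\bQ_p)$ permutes its simple ideals as it permutes their roots. It also applies to the two $K$-eigenspaces in $V$ when $K$ acts on $A$ and $p$ splits in $K$.

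\section{Monodromy of simple abelian varieties}

In this section $A$ is simple and non-CM, of dimension $g$.

\begin{lemma}\label{lem:sl2}
If $\fd$ has a Galois-stable ideal isomorphic to $\fsl_2$, then $n=2$ and $E$ is totally real.
\end{lemma}
\begin{proof}
By (M3) and (M4), a root of this ideal has nonzero integral slope. The ideal acts nontrivially on every $W_\sigma$, so $W_\sigma=\mathrm{Sym}^j\otimes W'_\sigma$ with $j\ge1$. As the slopes lie in $[0,1]$, we get that $j=1$, that $W'_\sigma$ is isoclinic, and that $W_\sigma$ has slopes $0$ and $1$.

All other roots therefore have slope zero. They form a Galois-stable set, so there are none, and $n=2$. The characters $\det W_\sigma(1)$ all have slope zero, so they are trivial. Hence $W_\sigma\simeq W_{\bar\sigma}$, and $\sigma=\bar\sigma$.
\end{proof}

\begin{proposition}\label{prop:table}
If $g\le5$, then $A$ belongs to one of the following rows, and Galois acts transitively on the simple ideals of $\fd$.
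\begin{center}
\begin{tabular}{llll}
\toprule
Row & $g$ & $\End^0(A)$ & $D$\\
\midrule
$(\mathrm{Sp})$ & $\le5$ & type I or II & $\prod_\sigma\Sp(W_\sigma)$\\
$(\mathrm{SO}_g)$ & $4,5$ & type III, $E=\bQ$ & $\SO(W)$\\
$(\mathrm{Mum})$ & $4$ & $\bQ$ & $\SL_2\otimes\SL_2\otimes\SL_2$\\
$(\mathrm U_g)$ & $3,4,5$ & imaginary quadratic & $\SL(W)$\\
$(\mathrm Q)$ & $4$ & quartic CM field & $\SL(W_\sigma)\times\SL(W_\tau)$\\
\bottomrule
\end{tabular}
\end{center}
\end{proposition}

For $g\le4$ the list is due to \cite{BJ}. We say that $A$ is of \emph{Mumford type} in row (Mum).

\begin{proof}
We use the standard list of small representations. In particular, the only irreducible symplectic representations of dimension at most $12$ of simple Lie algebras of rank at least $2$ are the standard representations of $\mathfrak{sp}_n$.

Let $E$ be totally real. Suppose that $D$ maps onto each $\Sp(W_\sigma)$, as it does when $n=2$. Since the $W_\sigma$ are not isomorphic, Goursat's lemma gives row (Sp).

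If $n>2$ and $e>1$, then $(e,m,n)=(2,1,4)$. The only other possible image is $\mathrm{Sym}^3\SL_2$. In that case there are at most two simple ideals, so by (M4) some root has slope at least $1/2$. Two slopes of $V$ then differ by at least $3/2$, which is impossible.

If $e=1$, then $W$ is symplectic of dimension at most $10$ or orthogonal of dimension at most $5$. The possibilities not in the table are higher symmetric powers of $\SL_2$ and tensor products of dimensions $2\cdot3$ and $2\cdot5$. Each has a Galois-stable $\fsl_2$, and Lemma \ref{lem:sl2} excludes it.

Now let $E$ be a CM field. If $n=2$, the lemma shows that $\fd$ has at least two simple ideals, which gives row (Q). Otherwise $E=K$, $m=1$ and $n=g$. Suppose that $D\ne\SL(W)$. Since $n\le5$, the representation $W|_D$ is then self-dual. So $W_{\bar\sigma}\simeq W_\sigma\otimes\chi$ for a character $\chi\ne1$ as in (M3), and $p$ splits in $K$. The slopes of $W$ are not all equal, and they are symmetric about their mean $c$. Here $c\ne1/2$, and $c\in\frac1n\bZ$ by (M4).

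If $n$ is $3$ or $5$, then $c$ is itself a slope, and (M4) forces its multiplicity to be $n$. This is a contradiction. If $n=4$, we may assume $c=1/4$, and the slopes are $0,0,\frac12,\frac12$. By the lemma, $D$ is $\Sp_4$ or $\SO_4$. These have respectively three roots and one root of slope $1/2$, contradicting (M4).

Transitivity follows from the lemma in rows $(\SO_4)$ and (Mum), and is clear in the others.
\end{proof}

\begin{proposition}\label{prop:six}
If $g=6$ and $A$ has type I or II, then the Tate classes on $A$ are generated by divisor classes.
\end{proposition}
\begin{proof}
Here $(e,m,n)$ is one of $(1,1,12)$, $(1,2,6)$, $(2,1,6)$, $(3,1,4)$, or else $n=2$. Suppose that $D$ does not map onto $\Sp(W_\sigma)$.

If $e=1$, then $W$ is a symmetric power of $\SL_2$, or a tensor product of dimensions $2\cdot3$, $2\cdot6$ or $3\cdot4$. Each has a Galois-stable $\fsl_2$ and is excluded.

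If $(e,n)=(2,6)$, then $W_\sigma$ is $\mathrm{Sym}^5$ or $\mathrm{Sym}^2\otimes\mathrm{std}$. The ideals acting through $\mathrm{Sym}^5$ or $\mathrm{Sym}^2$ form an orbit of size two. By (M4) and the bound on slopes, we are in the second case and both ideals have a root of slope $1/2$. The ideals acting through $\mathrm{std}$ then have slope zero, contradicting (M3).

The remaining case is $(e,m,n)=(3,1,4)$, with three copies of $\SL_2$ acting through $\mathrm{Sym}^3$. But $\mathrm{Sym}^3\SL_2$ and $\Sp_4$ have the same invariants in $\ext^\bullet W_\sigma$.

So in all cases $D$ and $\prod\Sp(W_\sigma)$ have the same invariants in $\ext^\bullet V$. These are generated by divisors \cite{Mi99a}.
\end{proof}

\section{Lifting and determinants}

\begin{lemma}\label{lem:lift}
A polarized abelian variety $X/\Omega$ with a $K$-action lifts to characteristic zero up to isogeny. If $p$ does not split in $K$, the signature $(a,b)$ of the lift can be chosen with $|a-b|\le2$.
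\end{lemma}
\begin{proof}
By Serre--Tate theory it suffices to lift the polarized $p$-divisible group. Up to isogeny it is an orthogonal sum of two kinds of pieces. The first kind is $\mathscr X\times\mathscr X^\vee$, with $\mathscr X$ simple as an object with $K_p$-action. The second kind is supersingular of height two, and occurs only if $p$ does not split.

If $p$ splits, lift each $\mathscr X$ arbitrarily. Otherwise, choose a field $K'\supset K_p$ in $\End^0(\mathscr X)$ whose degree over $\bQ_p$ is the height. Every set of $\dim\mathscr X$ embeddings of $K'$ is the type of a CM lift of $\mathscr X$ up to isogeny \cite[\S3.7]{CCO}. Distribute the type as evenly as possible over the two embeddings of $K_p$. The piece then contributes $0$ or $\pm2$ to $a-b$, with a sign that we may choose.

A piece of height two has a Lubin--Tate lift with either signature, and its polarization lifts. It contributes $\pm1$. Now choose the signs one after another so that every partial sum lies in $[-2,2]$.
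\end{proof}

Adjoining factors to adjust the discriminant goes back to Schoen, and is used in characteristic $p$ in \cite{Br,BJ}.

\begin{proposition}\label{prop:det}
Let $X/\Omega$ have dimension $n\le5$ and a $K$-action. Then $\ext^n_Kh^1(X)$ is constant, except possibly when $n=5$, $p$ splits, and the signature is $(1,4)$.
\end{proposition}
\begin{proof}
Take a lift as in Lemma \ref{lem:lift}. If $ab=0$, it is isogenous to a power of a CM elliptic curve. Otherwise $a,b\le3$. Multiply the lift by a product $Y$ of $6-n\ge1$ elliptic curves with CM by $K$, so as to reach signature $(3,3)$. Rescaling the polarization on one of them makes the determinant $-1$.

By Theorem \ref{thm:Markman} and specialization, $\ext^n_Kh^1(X)\otimes_K\ext_K^{6-n}h^1(Y_\Omega)$ is a sum of Tate motives. The second factor is constant and invertible over $K$, so the first is constant.
\end{proof}

\section{A normal function on split Weil sixfolds}

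\subsection{Sums of squares}
Let $\cB\to S$ be a polarized abelian scheme over a quasi-projective scheme of pure dimension over a field. Let $\pi:S'\to S$ be projective, with $S'$ integral and $\dim S'=\dim S$. For $\xi\in K^0(\cB_{S'})_\bQ$ and $z=\ch_2(\xi)$, put
\[
\sq(z)=\pi_*\bigl(\mathrm{pr}_1^*z\cdot\mathrm{pr}_2^*z\cap[\cB_{S'}\times_{S'}\cB_{S'}]\bigr).
\]
This is a cycle class of codimension $4$ on $\cB\times_S\cB$. A \emph{sum of squares} is a rational linear combination of such classes, for varying $S'$ and $\xi$.

\begin{lemma}\label{lem:sq}
Sums of squares are preserved by pullback along morphisms of smooth bases. They are also preserved by specialization, if $\cB$ extends over a flat quasi-projective model $\mathscr S$ of $S$ over a discrete valuation ring.
\end{lemma}
\begin{proof}
Refined pullback and specialization commute with proper pushforward, flat pullback and Chern classes \cite[Chapter 6 and \S20.3]{Fu}. For a morphism $f$ of smooth bases, replace $[S']$ by a cycle representing $f^![S']$.

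For specialization, take the closure of $S'$ in a product of relative Quot schemes. This gives a flat model $\mathscr S'$, projective over $\mathscr S$, on which the bundles defining $\xi$ extend to $\mathscr S'$-flat sheaves. These are perfect because $\cB$ is smooth over the base. Replace $[S']$ by the cycle of the special fibre of $\mathscr S'$.
\end{proof}

Now let $S$ be a connected component of a fine moduli space of split Weil sixfolds, with universal family $\cB$. It is a $9$-dimensional arithmetic quotient for a special unitary group $\mathsf G$ of signature $(3,3)$. Write $H^1(B,\bC)=W\oplus\ol W$ for a fibre $B$, so that $\mathsf G_\bC=\SL(W)$.

Let $\bV$ be the local system with fibre $\ext^3_KH^1(B,\bQ)$. Let $\psi\in\bV\otimes\bV$ be the nondegenerate tensor given by the polarization, and let $\lambda$ be the first Chern class of the Hodge bundle. We split Leray spectral sequences using multiplication by integers, and omit Tate twists.

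\begin{theorem}\label{thm:sq}
There is a sum of squares $\gamma$ on $\cB\times_S\cB$ with class $\lambda\otimes\psi\in H^2(S,\bV\otimes\bV)$.
\end{theorem}

\subsection{Markman's sheaf}
We use the following facts from \cite[\S\S1.3--1.5]{Ma}. Write $K=\bQ(\sqrt{-d})$ with $d\ge4$ even. Let $X$ be the Jacobian of a very general curve $\Sigma$ of genus three. Let $\cF_1$ and $\cF_2$ be the twists by $\cO(\Theta)$ of the ideal sheaves of suitable disjoint unions of $d+1$ translates of $\Sigma$ and of $-\Sigma$, respectively. Let $\Phi:D^b(X\times X)\to D^b(X\times\hat X)$ be Orlov's equivalence, and let $\mathcal P$ be the Poincar\'e bundle.
\begin{enumerate}
\item[(i)] $B_0=X\times\hat X$ is a split Weil sixfold for $K$. Up to shift, the dual of $\Phi(\cF_2\boxtimes\cF_1)$ is a sheaf $\cE$ of rank $r=8d$.
\item[(ii)] The map $e^{-c_1(\mathcal P)/2}\Phi:H^*(X)\otimes H^*(X)\to H^*(B_0)$ is $\mathsf G$-equivariant. On each factor, $\mathsf G$ acts through a spin representation of $\mathrm{Spin}(H^1(B_0))$ and fixes the class $v_i$ of $\ch\cF_i$. In particular, $H^{\rm odd}(X,\bC)\simeq W\oplus\ext^3W\oplus\ol W$.
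\item[(iii)] After tensoring with a twisted line bundle, $\cE$ deforms as a twisted sheaf over an analytic neighbourhood of $B_0$ in its moduli space.
\end{enumerate}

\begin{proposition}\label{prop:nf}
There are a smooth connected $S'$, a projective generically finite surjection $\pi:S'\to S$, and a cycle $z\in\mathrm{CH}^2(\cB_{S'})_\bQ$ whose class is a nonzero element of $H^1(S',\bV)$.
\end{proposition}
\begin{proof}
All families of split Weil sixfolds for $K$ become isogenous over common finite \'etale covers. We may therefore assume that $B_0$ is a fibre of $\cB$.

\emph{Step 1: the Abel--Jacobi invariant at $B_0$.} For a rational cycle $z$ on a complex abelian variety $Y$, let
\[
a(z)\in H^{\rm odd}(Y,\bQ)\otimes\bR/\bQ
\]
be the Abel--Jacobi invariant of $\frac12(z-[-1]^*z)$. It satisfies $a(zz')=a(z)[z']+[z]a(z')$. It also commutes with symmetric correspondences, such as the one induced by $\Phi$.

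Let $\bar a(z)$ be its image modulo the sum of all Hodge substructures of level one. Then $\bar a$ vanishes on divisors and on algebraically trivial cycles. By Ceresa's theorem \cite{Ce,Ha}, $\bar a(\Sigma)\ne0$. Thus $\bar a(\ch\cF_1)=-(d+1)\bar a(\Sigma)\ne0$, and
\[
\bar a(\ch(\cF_2\boxtimes\cF_1))=\bar a(\ch\cF_2)\otimes v_1+v_2\otimes\bar a(\ch\cF_1)\ne0.
\]

Let $\kappa=\ch\cdot e^{-c_1/\mathrm{rank}}$ be the normalized Chern character of $\Phi(\cF_2\boxtimes\cF_1)$, taken in the Chow ring. Its components agree up to sign with those for $\cE$. Applying (ii) to $v_2\otimes v_1$ shows that the class $c_1/\mathrm{rank}-c_1(\mathcal P)/2$ is $\mathsf G$-invariant. So the cohomological isomorphism $\Psi=e^{-c_1/\mathrm{rank}}\Phi$ is equivariant.

It follows that $\bar a(\kappa)$ is nonzero and comes from the submodule
\[
\Psi\bigl(H^{\rm odd}(X)\otimes v_1+v_2\otimes H^{\rm odd}(X)\bigr).
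\]
The constituents $W$ and $\ol W$ of this submodule have level one. Hence, for some $j$, the invariant $a(\kappa_j)$ has a nonzero component in the $\ext^3W$-isotypic part of $H^{2j-1}(B_0)$. Choose a rational $\mathsf G$-map $\epsilon:H^{2j-1}(B_0)\to\ext^3_KH^1(B_0)$ with $\epsilon(a(\kappa_j))\ne0$.

\emph{Step 2: algebraization.} By (iii), the derived tensor product $\cE^{\otimes r}\otimes(\det\cE)^{-1}$ extends to an untwisted perfect complex over a small polydisc in $S$. After shrinking the polydisc, its class is a combination of vector bundles. These give a holomorphic map to a product of relative Quot schemes of $\cB/S$.

Let $S'$ be a resolution of the Zariski closure of the image in the locus of locally free quotients. It dominates $S$. The Chern character of the complex is the $r$-th power of the normalized Chern character of $\cE$. Extracting the root gives an algebraic cycle on $\cB_{S'}$ that restricts to $\kappa_j$ on one fibre.

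The image under $\epsilon$ of its normal function is not torsion. Since $H^0(S',\bV)=0$, the class of this normal function in $H^1(S',\bV)$ is nonzero, by the theorem of the fixed part (see \cite{Ha}).

By the first fundamental theorem for $\SL_6$, the tensor $\epsilon$ is generated by divisor classes and Weil classes. It is therefore algebraic by Theorem \ref{thm:Markman}. After a generically finite base change, we obtain a cycle of codimension two with a nonzero component in $H^1(S',\bV)$.

Cutting $S'$ by general hyperplanes down to dimension $9$ is surjective on fundamental groups, so it keeps this component nonzero. Compactify $S'$ over $S$, resolve, and take the closure of the cycle. Finally, apply the projector onto $\bV$, which is a rational combination of pullbacks by elements of $K$.
\end{proof}

\subsection{The square of the normal function}
\begin{proof}[Proof of Theorem \ref{thm:sq}]
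For every algebraic representation $N$ of $\mathsf G_\bC$,
\begin{equation}\label{eq:H2}
H^2(S,N)=\lambda\otimes N^{\mathsf G}.
\end{equation}
Indeed, the Baily--Borel boundary has codimension $5$, so $H^2$ equals intersection cohomology. This is $L^2$-cohomology \cite{Lo,SS}, which is computed by the discrete spectrum \cite{BC}. Infinite-dimensional unitary representations have no cohomology below the real rank, which is $3$ \cite[V.3.4]{BW}. The trivial representation contributes $H^2(\mathrm{Gr}(3,6))\otimes N^{\mathsf G}$.

Let $z$ be as in Proposition \ref{prop:nf}, with class $\zeta$. Let $z'$ be a cycle with class $\sqrt{-d}\,\zeta$, for the $K$-structure of $\bV$. In the class of $d\sq(z)+\sq(z')$, the components in $\ext^3W\otimes\ext^3W$ and in its conjugate cancel. The class is also alternating in the two factors $\bV$. By \eqref{eq:H2}, it equals $c\,\lambda\otimes\psi$ for some $c\in\bQ$.

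It remains to see that $c\ne0$. A general linear curve section $Z$ of the Baily--Borel compactification lies in $S$. Its preimage $Z'$ in $S'$ is a smooth projective curve, and $\pi_1(Z')\to\pi_1(S')$ is onto \cite[Theorem 1.1]{FL}. So $\zeta|_{Z'}$ is a nonzero Hodge class in the polarized Hodge structure $H^1(Z',\bV)$ \cite{Zu}. By the Hodge--Riemann relations, $\int_{Z'}\langle\zeta,\zeta\rangle\ne0$. Contracting $c\,\lambda\otimes\psi$ with the polarization and integrating over $Z$ gives $\pm2d$ times this number.
\end{proof}

\section{Cycles from families inside an isogeny class}

\subsection{Sixfolds}
\begin{theorem}\label{thm:G}
Let $B/\Omega$ be a polarized abelian sixfold with an action of $K$, where $p$ is inert in $K$. Suppose that its Tate module has determinant $-1$ at every prime other than $p$. Suppose also that its Newton polygon is
\[
\bigl\{(\tfrac12-\tfrac1{2r})^{2r},\ (\tfrac12)^{12-4r},\ (\tfrac12+\tfrac1{2r})^{2r}\bigr\}
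\]
for some $r\in\{1,2,3\}$. Then $\ext^3_Kh^1(B)(1)$ is an $h^1$-motive.
\end{theorem}

In the proof, signatures refer to the action of $\cO_K$ on Lie algebras. The change of signature in Step 2 is an instance of the exotic Hecke correspondences of \cite{XZ}.

\begin{proof}
\emph{Step 1: signature $(5,1)$.} Up to isogeny, the non-supersingular part of $B[p^\infty]$ is $\mathscr X\times\mathscr X^\vee$. Here $\mathscr X$ is the isoclinic strict $\cO_{K_p}$-module of height $r$ and dimension $r-1$. This part is principally polarized, of signature $(r-1,0)+(r,1)$.

The supersingular part is classified by a hermitian space $\langle1,\dots,1,p^b\rangle$ over $K_p$, with $b\in\{0,1\}$; put $b=0$ if $r=3$. The isogeny $C\to C/\alpha_p$ reverses the signature and pulls the principal polarization back to $p$ times the principal one. So this part has a principally polarized model of signature $(6-2r-b,b)$.

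After an isogeny, $B$ thus has an $\cO_K$-action of signature $(5-b,1+b)$ and a polarization of degree prime to $p$. The moduli space of such objects is smooth over $\bW(\Omega)$ \cite[\S5]{Ko}, so $B$ lifts. Let $\delta$ be the determinant of a lift. Then $-\delta$ is a local norm away from $p$ by hypothesis. It is a local norm at $p$ because the lattice is self-dual there. By the product formula $\delta<0$, so $b=0$.

\emph{Step 2: a complete curve of signature $(3,3)$.} Let $\Lambda=\Lambda^+\oplus\Lambda^-$ be the covariant Dieudonn\'e module, decomposed under $\cO_K$, with $\dim\Lambda^+/\mathsf V\Lambda^-=5$. The two summands are dual to each other. The sesquilinear form $\beta(u,v)=\langle\mathsf Fu,v\rangle$ on $\Lambda^-$ has rank one modulo $p$.

Its left and right kernels modulo $p$ meet in a space of dimension at least $4$. On that space, $p^{-1}\beta(\xi,\xi)\bmod p$ is a well-defined homogeneous polynomial. So infinitely many lines $[\xi]$ lie in both kernels and annihilate this polynomial. For each of them put
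\[
\Lambda_\xi^-=\Lambda^-+\bW(\Omega)p^{-1}\xi,\qquad \Lambda^+_\xi=(\Lambda_\xi^-)^\vee\subset\Lambda^+.
\]
The conditions on $\xi$ say that $\beta$ is integral on $\Lambda^-_\xi$. Hence $\Lambda_\xi^+\oplus\Lambda_\xi^-$ is stable under $\mathsf F$ and $\mathsf V$. It is self-dual of signature $(3,3)$, and lies between $p\Lambda$ and $p^{-1}\Lambda$.

So $B[p^2]$ has infinitely many $\cO_K$-stable Lagrangian subgroup schemes whose quotient has signature $(3,3)$. These are the points of a projective scheme. We obtain a smooth projective curve $Z$ and a family of such quotients, with an isogeny $B\times Z\to\cB_Z$.

The family defines a map from $Z$ to a connected component $\mathscr S$ of the smooth moduli space of signature $(3,3)$ over $\bW(\Omega)$. The map is not constant, because only finitely many homomorphisms pull one given polarization back to another. The determinant of the Hodge bundle is ample \cite{MB}, so $\deg_Z\lambda>0$.

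\emph{Step 3: the cycles.} The geometric generic fibre of $\mathscr S$ is connected, since $\mathscr S$ is smooth and has a section. It parametrizes split Weil sixfolds, by the computation in Step 1.

After a finite extension of $\bW(\Omega)$, specialize the cycle $\gamma$ of Theorem \ref{thm:sq}. As $\mathscr S$ is smooth, there is a specialization map on $l$-adic cohomology, compatible with cycle classes. So the specialized cycle still has class $\lambda\otimes\psi$.

Pull it back to $B\times B\times Z$ and push it forward to $B\times B$. By Lemma \ref{lem:sq}, there are smooth projective curves $Z_j$, cycles $z_j\in\mathrm{CH}^2(B\times Z_j)_\bQ$ and numbers $n_j\in\bQ$ such that
\[
\psi=\sum_jn_j\int_{Z_j}\mathrm{pr}_1^*[z_j]\cup\mathrm{pr}_2^*[z_j]\quad\text{in }H^6(B\times B).
\]
Let $N\subset H^3(B)$ be the sum of the images of the maps $z_{j*}:H^1(Z_j)(-1)\to H^3(B)$. The $(3,3)$ K\"unneth component of the right side lies in $N\otimes N$. Since $\psi$ is nondegenerate, $N$ contains $\ext^3_KH^1(B)$. By semisimplicity, $\ext_K^3h^1(B)(1)$ is a summand of $\bigoplus_jh^1(Z_j)$.
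\end{proof}

\subsection{Fourfolds}
\begin{proposition}\label{prop:four}
Let $X/\Omega$ be an abelian fourfold with a $K$-action. Assume one of the following:
\begin{enumerate}
\item[(a)] $p$ is inert in $K$, and $X$ has Newton polygon $\{0^2,(\frac12)^4,1^2\}$;
\item[(b)] up to isogeny, $X$ has a polarized lift $\widetilde X$ of signature $(2,2)$ whose determinant $\delta$ is not a norm at $p$.
\end{enumerate}
Then $\ext^2_Kh^1(X)\otimes h^1(C)(1)$ is an $h^1$-motive.
\end{proposition}
\begin{proof}
(a) Embed $K$ in $\End^0(C)$ and put $B=X\times C^2$. Since $p$ is inert, there is a positive rational number with prescribed norm residue symbols at all other primes, almost all trivial. So we can rescale the polarization on one factor $C$ to make Theorem \ref{thm:G} apply, with $r=1$.

The summand $\ext^2_Kh^1(X)\otimes_Kh^1(C)(1)$ of $\ext^3_Kh^1(B)(1)$ is then an $h^1$-motive. Its translates under $\End^0(C)$ span the tensor product over $\bQ$.

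(b) Let $\cY\to Z$ be the family of polarized surfaces with a $K$-action of signature $(1,1)$ and determinant $-\delta$, over a connected Shimura curve. These surfaces have multiplication by the quaternion algebra $(K,\delta)$, which is ramified at $p$. So $Z$ is complete, and $\cY$ extends over a flat projective model of $Z$. All fibres in characteristic $p$ are supersingular, because a $p$-adic division quaternion algebra cannot act on an \'etale part of rank one or two.

The sixfolds $\widetilde X\times\cY$ are split. Pulling back $\gamma$ gives a sum of squares $\gamma_Z$.

Let $\theta_1,\theta_2$ be the symmetric polarization classes of the two factors of $\cY\times_Z\cY$, and let $\wp$ be the Poincar\'e class of the polarization. Multiply $\gamma_Z$ by $\wp\theta_1\theta_2$ and push forward to $\widetilde X\times\widetilde X$. This operation selects the part of degree one in each copy of $\cY$ and contracts the two copies by the polarization. The resulting class is thus a nondegenerate tensor in $\ext^2_KH^1(\widetilde X)\otimes\ext^2_KH^1(\widetilde X)$.

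The operation commutes with specialization. By Lemma \ref{lem:sq}, $\gamma_Z$ specializes to a sum of squares $\sq(z_j)$ over projective curves $Z_j$. After replacing $Z_j$ by a smooth finite cover, the supersingular family $\cY_{Z_j}$ is isogenous to $C^2\times Z_j$. Only the component of $z_j$ in $H^2(X)\otimes H^1(C^2)\otimes H^1(Z_j)$ contributes to our tensor.

As in Step 3 above, $\ext^2_Kh^1(X)$ is therefore a summand of $\bigoplus_jh^1(C^2)\otimes h^1(Z_j)$. We conclude because $h^1(C)^{\otimes2}(1)$ is trivial.
\end{proof}

\begin{corollary}\label{cor:Z}
If $X$ is an abelian surface of $p$-rank one, then $h^2_{\rm prim}(X)\otimes h^1(C)(1)\simeq h^1(Y)$ for a fivefold $Y$. Zarhin's minuscule weights conjecture fails in dimension five for every $p$.
\end{corollary}
\begin{proof}
Apply (a) to $X\otimes\cO_K$, with $p$ inert in $K$. Its exterior square over $K$ is $h^2(X)^{\oplus2}$. For generic $X$ we have $D(X)=\Sp_4$ \cite{AP}, and $H^1(Y)$ is two copies of its five-dimensional representation.
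\end{proof}

\begin{remark}\label{rem:nogo}
Theorem \ref{thm:sq} is false for every determinant $-\delta$ other than $-1$. Choose $p$ at which $\delta$ is not a norm. Run the proof of (b) with the same $\cY$, but with $\widetilde X$ the square of a surface that has ordinary reduction. It would produce an $h^1$-motive with the slope $-1/2$.
\end{remark}

\section{Fourfolds of Mumford type}

\begin{theorem}\label{thm:Mum}
If $A$ is of Mumford type, then $G(A)=M(A)$.
\end{theorem}

We will find $h^1(A)$ inside $\ext^3_Kh^1(B)(1)$, for a sixfold $B$ with an action of a sextic CM field. In this section we make realizations covariant by passing to dual abelian varieties.

\subsection{Isocrystals on a disc}
Put $R=\bF[[t]]$ and $\cR=\bW(\bF)[[t]][1/p]$, with Frobenius lift $\varphi(t)=t^p$. Let $\widehat\cR$ be the fraction field of the completed local ring of $\bW(\bF)[[t]]$ at $(p)$. An $F$-isocrystal over $R$ is a finite free $\cR$-module with a connection and a compatible Frobenius. A \emph{reparametrization} is base change along an injective local $\bF$-homomorphism $R\to R$.

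An $F$-isocrystal with constant Newton polygon has a slope filtration, and an isoclinic one is constant \cite[\S\S2.6--2.7]{Ka}. Dieudonn\'e crystals over $R$ are equivalent to $p$-divisible groups \cite{dJ}. With the theorems of Serre--Tate and Grothendieck, this gives:
\begin{equation}\label{eq:ST}
\parbox{0.82\textwidth}{a quasi-isogeny between the special fibres of two abelian schemes over $R$ lifts if its crystalline realization extends over $R$.}
\end{equation}

\begin{lemma}\label{lem:disc}
Let $\cN_1,\cN_2,\cN$ be $F$-isocrystals over $R$.
\begin{enumerate}
\item An isomorphism $\alpha$ between the special fibres of $\cN_1$ and $\cN_2$ extends if conjugation by $\alpha$ extends to an isomorphism of algebra objects $\cEnd\,\cN_1\simeq\cEnd\,\cN_2$.
\item If $\cN$ has generic slopes in $[0,1]$, then after reparametrization it comes from a $p$-divisible group. Any given order in $\End\cN$ can be made to act on this group.
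\end{enumerate}
\end{lemma}
\begin{proof}
(1) The intertwiners form an $F$-isocrystal of rank one, which is constant.

(2) Over the perfection of $\bF((t))$ there is a lattice stable under $\mathsf F$, $\mathsf V$ and the order. By approximating a basis, it descends to $\widehat\cR$ after adjoining some $t^{1/p^a}$. Increasing $a$ makes the connection matrix divisible by $p$. The intersection of this lattice with $\cN$ is a reflexive, hence free, $\bW(\bF)[[t]]$-module. It is a Dieudonn\'e crystal.
\end{proof}

\subsection{The quaternion isocrystal}\label{sub:Q}
Let $\cM$ be the $F$-isocrystal of $A$ on $U$, and let $\fd_p\subset\cEnd\,\cM$ be the derived Lie algebra of its monodromy group. Then $F_p=\End(\fd_p)$ is a cubic \'etale $\bQ_p$-algebra. Write $F_p=\prod_\fq F_\fq$, with factors of degrees $d_\fq$.

The rule $uv=\frac12[u,v]+\frac18\mathrm{Killing}_{F_p}(u,v)$ makes $\cQ=F_p\oplus\fd_p$ a quaternion algebra over $F_p$ in the category of $F$-isocrystals. Its corestriction to $\bQ_p$ is $\cEnd\,\cM$.

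At any point, $\cQ_\fq$ has slopes $-s_\fq,0,0,s_\fq$, each repeated $d_\fq$ times, with $s_\fq\ge0$. The numbers $d_\fq s_\fq$ are integers. Their sum is the largest slope of $\cEnd\,\cM$, so it is at most $1$. By semicontinuity, there is one factor $\fp$, of degree $d$, such that at each point either the fibre is supersingular, or
\begin{equation}\label{eq:slopes}
s_\fp=1/d\quad\text{and}\quad s_\fq=0\text{ for }\fq\ne\fp.
\end{equation}

Let $x$ and $T$ be as in (M2). An \emph{arc} at $x$ is a map $\Spec R\to U_\bF$ centred at $x$. Call it \emph{moving} if the pullback of $A$ to its generic point is not CM.

\begin{lemma}\label{lem:arc}
Let $\gamma_1,\gamma_2$ be moving arcs at $x$, and let $\alpha\in T(\bQ)\subset\End^0(A_x)^\times$. After reparametrizing each arc, $\alpha$ lifts to a quasi-isogeny $\gamma_1^*A\to\gamma_2^*A$.
\end{lemma}
\begin{proof}
The point $x$ is not supersingular, so the Newton polygon is constant along both arcs. The factors $\gamma_i^*\cQ_\fq$ with $\fq\ne\fp$ are constant.

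Let $\cN_i$ be the quotient of $\gamma_i^*\cQ_\fp$ by the left ideal generated by its subobject of slope $-1/d$. It has rank two over $F_\fp$ and slopes $0$ and $1/d$, and $\gamma_i^*\cQ_\fp=\cEnd_{F_\fp}\cN_i$. Conjugation by $\alpha$ induces an $F_\fp$-linear automorphism of the common special fibre of $\cN_1$ and $\cN_2$.

By Lemma \ref{lem:disc}(2), we may assume that $\cN_i$ comes from a one-dimensional $p$-divisible group with an action of $\cO_{F_\fp}$. Up to isogeny, this group is an extension of $F_\fp/\cO_{F_\fp}$ by a fixed Lubin--Tate group $\mathscr L$. It therefore has a Serre--Tate parameter $c_i\in\mathscr L(tR)\otimes\bQ$. There is $a\in F_\fp^\times$ such that our automorphism extends to $\cN_1\simeq\cN_2$ whenever $ac_1=c_2$.

If $c_i=0$, then $\gamma_i^*\cQ$ is constant. By Lemma \ref{lem:disc}(1) and \eqref{eq:ST}, the arc would not be moving. So for large $N$, the points $p^Nac_1$ and $p^Nc_2$ are nonzero power series $f_1,f_2\in tR$. A branch of the curve $f_1(t_1)=f_2(t_2)$ gives reparametrizations after which $ac_1=c_2$.

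Conjugation by $\alpha$ now extends to $\cQ$, and hence to $\cEnd\,\cM$. Apply Lemma \ref{lem:disc}(1) and \eqref{eq:ST}.
\end{proof}

\subsection{Reduction to a complete curve}
Choose a curve $U_1\to U$ with the same $l$-adic monodromy \cite[Proposition 2.17]{Dr}, and take $x$ on it. Apply Lemma \ref{lem:arc} with $\alpha=1$ to two arcs: the completion of $U_1$ at $x$, and an arc whose local coordinates are algebraically independent. It shows that $A$ is isogenous, over an algebraically closed field, to the generic fibre over $U_1$. Algebraic classes do not change under extensions of algebraically closed fields. So we may assume that $U$ is a curve.

Next, $A$ has potentially good reduction everywhere; the argument is Noot's \cite{No}. By Proposition \ref{prop:table} and Chebotarev's theorem, there is a prime $l'$ at which the derived monodromy group is $\bQ_{l'}$-simple. A nonzero rational nilpotent element of its Lie algebra has three nonzero components. Its square is then nonzero on the Tate module, so it is not the logarithm of a local monodromy. After a finite cover, we may therefore assume that $U$ is complete.

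Finally, $U$ has a supersingular point $y$. Otherwise $\fd_p$ would have a slope filtration on $U$, which is overconvergent because $U$ is complete. Its first step would be a nonzero nilpotent ideal of a semisimple Lie algebra.

\subsection{Rationality at a supersingular point}
\begin{proposition}\label{prop:rat}
There are a totally real cubic field $F$, a totally definite quaternion algebra $\Delta/F$, and an embedding $\fsl_1(\Delta)\subset\End^0(A_y)$ whose $l$-adic realization is $\fd$ and whose crystalline realization is $\fd_{p,y}$. Moreover, $\Cor\Delta=\End^0(A_y)$.
\end{proposition}
\begin{proof}
Let $\cK=\bF(U)$ and $\Pi=\Aut(\ol\cK/\cK)$. Let $\cH$ be the group of pairs $(\sigma,\phi)$, where $\sigma\in\Aut(\ol\cK/\bF)$ and $\phi:\sigma^*A\to A$ is a quasi-isogeny over $\ol\cK$. It contains $\Pi$ and acts on each rational Tate module $V_u$, $u\neq p$. It preserves the polarization up to a scalar.

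Let $D_u$ be the derived monodromy group over $\bQ_u$. It is the neutral component of the Zariski closure of $\Pi$, and the image of $\Pi$ contains an open subgroup of $D_u(\bQ_u)$. Since $\sigma(\cK)$ and $\cK$ have a common finite extension, $\cH$ normalizes $D_u$.

\emph{The image of $\cH$ contains $T(\bQ)$.} Fix a place of $\ol\cK$ above $x$. Apply Lemma \ref{lem:arc} to $\alpha\in T(\bQ)$, taking both arcs to be the completion of $U$ at $x$. We get embeddings $j_1,j_2:\ol\cK\to\ol{\bF((t))}$ inducing the fixed place, and a quasi-isogeny $j_1^*A\to j_2^*A$ that reduces to $\alpha$.

If $j_1$ and $j_2$ had different images, the two pullbacks of $A$ to the generic point of $U\times U$ would be isogenous. Specializing one variable would show that $A$ is CM. So the images agree, and we obtain an element of $\cH$ acting as $\alpha$.

\emph{The stabilizer of $y$.} Fix a place of $\ol\cK$ above $y$, with stabilizer $\cH_y$. The group $\cH$ permutes the supersingular places of $\ol\cK$, and these form finitely many $\Pi$-orbits. So $\cH$ is a finite union of sets $\Pi h\cH_y$.

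By reduction, $\cH_y$ acts on $V_u$ through quasi-isogenies of $A_y$. Let $I$ be the Zariski closure of these in the $\bQ$-group $\End^0(A_y)^\times$. It is reductive, because $I(\bR)$ is compact modulo scalars.

Choose $u$ such that $T$ splits over $\bQ_u$. The image of $T(\bQ)$ has finite index in $T(\bQ_u)/T(\bZ_u)$. Conjugating an open subgroup of $D_u(\bQ_u)$ by $T(\bQ)$, we see that the image of $\cH$ contains the $\bQ_u$-points of every root subgroup.

The image of $\cH$ in the affine variety $\GL(V_u)/I_{\bQ_u}$ is bounded. A bounded polynomial function on $\bQ_u$ is constant, so every root subgroup lies in $I_{\bQ_u}$. Thus $I_{\bQ_u}$ contains and normalizes $D_u$. The derived Lie algebra $\mathfrak i$ of $I$ is therefore a $\bQ$-form of $\fsl_2^3$, compact over $\bR$. This means that $\mathfrak i=\fsl_1(\Delta)$, with $\Delta$ totally definite over a totally real cubic algebra $F$, and that $\Cor\Delta=\End^0(A_y)$.

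\emph{Other realizations.} For every $u\ne p$, the group $I$ normalizes $D_u$. So $\mathfrak i\otimes\bQ_u=\mathrm{Lie}\,D_u$ by dimension. Taking $u=l'$ shows that $F$ is a field.

An element of $\cH_y$ is a quasi-isogeny $f_1^*A\to f_2^*A$, for two finite maps $f_1,f_2$ from a curve to $U$. By (M2), $f_i^*\fd_p$ is the derived monodromy Lie algebra of $f_i^*\cM$. So the quasi-isogeny matches these two subobjects. Hence $I$ normalizes $\fd_{p,y}$, and we conclude by dimension again.
\end{proof}

\subsection{Twisting isocrystals}
From now on, $R$ is the completed local ring of $U_\bF$ at $y$. By Proposition \ref{prop:rat}, $F_p=F\otimes\bQ_p$ and $\cQ_y=\Delta\otimes\bW(\bF)[1/p]$.

\begin{lemma}\label{lem:tw}
There is a tensor functor $N\mapsto N^{\rm tw}$ from isocrystals over $\bF$ with an action of $\SL_1(\Delta)$ to $F$-isocrystals over $R$, with the following properties.
\begin{enumerate}
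\item The special fibre of $N^{\rm tw}$ is $N$, and $\cM_R=\cM_y^{\rm tw}$.
\item Let $N$ be a $\Delta_\fq$-module, isoclinic of slope $s$. If $\fq\ne\fp$, then $N^{\rm tw}$ has slope $s$. If $\fq=\fp$, its generic slopes are $s\pm\frac1{2d}$, with equal multiplicities.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $\cQ_R$ is a matrix algebra over $F\otimes\cR$. The factors with $\fq\ne\fp$ are constant. The factor $\cQ_\fp$ splits over $\widehat\cR$, since the first step of its slope filtration there consists of nilpotent elements. Intersect $\cQ_{\fp,R}$ with a maximal order of $\cQ_\fp\otimes\widehat\cR$. We get a reflexive algebra over a product of two-dimensional strictly henselian regular local rings, which is Azumaya in codimension one. It is therefore a matrix algebra.

So we may identify $\cQ_R$ with $\Delta\otimes\cR$, compatibly with the fibre at $t=0$. Its Frobenius is $\mathrm{Ad}(g)\circ\varphi$ for some $g$ with $g(0)=1$. Its connection is $\mathrm d+\mathrm{ad}\,\omega$, with $\omega$ valued in $\fsl_1(\Delta)$.

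The unit $\Nrd g$ has constant term $1$, so it has integral coefficients, and $w=\prod_{i\ge0}\varphi^i(\Nrd g)$ converges. Choose $h$ with $h(0)=1$ and $\Nrd h=w$. Changing the identification by $h$ replaces $g$ by $h^{-1}g\varphi(h)$, which has norm one.

The compatibility of $g$ and $\omega$ is an identity in the Lie algebra, so it holds in every representation. Put $N^{\rm tw}=(N\otimes\cR,\ g\circ\varphi,\ \mathrm d+\omega)$. Property (1) follows from Lemma \ref{lem:disc}(1). In (2), $\cEnd_{F_\fq}(N^{\rm tw})$ is the tensor product of $\cQ_\fq$ with an isocrystal of slope zero, and $\det N^{\rm tw}$ is constant. So (2) follows from \eqref{eq:slopes}.
\end{proof}

It follows that $\Delta$ is ramified at $\fp$. Otherwise, twisting $F_\fp^2$ would give the slope $\frac1{2d}$ with multiplicity $d$. The invariants of $\Delta$ above $p$ add up to $1/2$, since $\Cor\Delta=\End^0(A_y)$. So $\Delta$ splits at $\fq$ if $\fq\ne\fp$ and $d_\fq=2$.

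\subsection{The auxiliary sixfold}
\begin{proof}[Proof of Theorem \ref{thm:Mum}]
Choose $K$ inert at $p$, such that no finite place prime to $p$ at which $\Delta$ ramifies splits in $E=FK$. A place $\fq\mid p$ splits in $E$ exactly when $F_\fq\simeq K_p$.

\emph{Step 1: the special fibre.} We construct a sixfold $B_0/\bF$ with an action of $\Delta\otimes K$.

If $F_\fp\not\simeq K_p$, then $\Delta\otimes K\simeq \mathrm M_2(E)\subset \mathrm M_6(K)$. We take $B_0=C^6$.

If $F_\fp\simeq K_p$, then $\Delta\otimes K$ is ramified exactly at the two places $\mathfrak P,\ol{\mathfrak P}$ above $\fp$. Let $\beta$ generate a power $\mathfrak P^k$. The Weil $p^{4k}$-number $p^{2k}\beta/\bar\beta$ has slopes $\frac34,\frac14,\frac12$ at the three places of $E$ above $p$, so all its powers generate $E$. By Honda--Tate theory it defines a sixfold $B_0$ with $\End^0(B_0)=\Delta\otimes K$.

In both cases, choose a polarization inducing the product of the canonical involutions of $\Delta$ and $K$ \cite[Lemma 9.2]{Ko}. It is preserved by $\SL_1(\Delta)$. Since $\Cor\Delta$ splits at all primes other than $p$, formula \eqref{eq:cor} shows that the Tate modules of $B_0$ have determinant $-1$.

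\emph{Step 2: the deformation.} Twist the isocrystal of $B_0$. Its polarization and its $E$-action extend to the twist. By Lemma \ref{lem:tw}(2), the generic Newton polygon is the one in Theorem \ref{thm:G}, with $r=d$ in the first case and $r=1$ in the second.

After reparametrization, Lemma \ref{lem:disc}(2) and Serre--Tate theory give a polarized abelian scheme $B/R$ with this isocrystal. It has an $E$-action, and its special fibre is isogenous to $B_0$.

Let $P$ be the summand of $\ext_K^3h^1(B)(1)$ on which $E^\times$ acts through $N_{E/K}$. It is cut out by endomorphisms of $B$. Its $l$-adic realization is
\begin{equation}\label{eq:P}
(W_1\otimes W_2\otimes W_3)(1)\ \oplus\ (\ol W_1\otimes\ol W_2\otimes\ol W_3)(1),
\end{equation}
where $W_i$ and $\ol W_i$ are the six two-dimensional eigenspaces of $E$.

By Theorem \ref{thm:G}, $P\simeq h^1(J)$ over $\Omega=\ol{\bF((t))}$ for some eightfold $J$. This is also an isomorphism of Chow motives \cite{Kim}. After reparametrization it is defined over $\bF((t))$, and $J$ has good reduction by the N\'eron--Ogg--Shafarevich criterion. The closure of the correspondence gives a morphism of $F$-isocrystals over $R$ between the realizations of $P$ and $J$. It also gives an isomorphism $P_0\simeq h^1(J_0)$ of Chow motives on the special fibre.

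\emph{Step 3: comparison with $A$.} The Lie algebra $\fsl_1(\Delta)$ acts on $P_0$, and hence on $J_0$. By \eqref{eq:P}, its enveloping algebra acts through the quotient $\Cor\Delta=\End^0(A_y)$.

In both cases of Step 1, $P_0$ has the single slope $1/2$. So $J_0$ is isogenous to $A_y^2$. By the Skolem--Noether theorem, there is an $\fsl_1(\Delta)$-equivariant isogeny $A_y^2\to J_0$.

The isocrystals of $A^2$ and $P$ over $R$ are the twists of their special fibres. So the crystalline realization of this isogeny extends over $R$, and the isogeny lifts by \eqref{eq:ST}. Hence
\[
h^1(A_\Omega)^{\oplus2}\simeq P_\Omega.
\]
By \eqref{eq:P}, $M(A)$ is contained in $\GL_2\otimes\GL_2\otimes\GL_2$. This group is connected of dimension $10=\dim G(A)$, so $M(A)=G(A)$.
\end{proof}

\section{The Tate conjecture for products}

\subsection{Factors with common monodromy}
\begin{proposition}\label{prop:link}
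Let $X,Y$ be non-isogenous simple non-CM abelian varieties of dimension at most $5$, not obstructed in either order. Suppose that a simple ideal of $\mathrm{Lie}\,D(X\times Y)$ acts nontrivially on both. Then, up to order, $X$ is in row $(\mathrm{Sp})$, $Y$ is in row $(\mathrm{Mum})$, $(\SO_4)$ or $(\SO_5)$, and $h^1(Y)$ lies in the Tannakian category generated by $h^1(X)$ and $h^1(C)$.
\end{proposition}
\begin{proof}
By Galois transitivity, $D(X)$, $D(Y)$ and $D(X\times Y)$ have the same Lie algebra.

Suppose that $X$ is in row (Q). Its two simple ideals are permuted through the real quadratic subfield of $\End^0(X)$. So $Y$ is in row $(\SO_4)$ or has this field in its centre. This is (O1).

Suppose that $X$ is in row $(\mathrm U_n)$. Then so is $Y$, with the same field $K$, and we may write $W(Y)=W(X)\otimes\chi$ with $\chi\ne1$. By (M3), $p$ splits in $K$ and $\nu(\chi)\ne0$. Since $W(X)$ is not isoclinic, $|\nu(\chi)|<1$. By (M4), the denominator of $\nu(\chi)$ divides the multiplicity of every slope of $W(X)$. So $n=4$, and the two sets of slopes are $0,0,\frac12,\frac12$ and $\frac12,\frac12,1,1$. This is (O3).

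Both centres are therefore totally real. If $X$ and $Y$ were in the same row, they would share a constituent and be isogenous by (M1). Three cases remain. In each we exhibit an $h^1$-motive, generated by $X$ and $C$, whose realization contains $W(Y)$ as a representation of $\fd$. This suffices by (M1), because $G(X\times Y\times C)$ is generated by its derived group and the homotheties.

\emph{$Y$ is in row $(\mathrm{Mum})$.} Then $X$ is a threefold with multiplication by a cubic field, and $W(Y)\subset H^3(X)(1)$. Put $B=X\otimes\cO_K$, with $p$ inert in $K$. Its hermitian forms are hyperbolic. By \eqref{eq:slopes}, it has the Newton polygon of Theorem \ref{thm:G} with $r=d$. So $h^3(X)(1)$ is an $h^1$-motive.

In the other two cases, $H^1(X)=W_4^{\oplus m}$ with $\dim W_4=4$ and $m\le2$. Here $W_4$ is irreducible if $Y$ is in row $(\SO_5)$, and is $W_\sigma\oplus W_\tau$ if $Y$ is in row $(\SO_4)$. In both cases $W(Y)\subset\ext^2W_4\otimes H^1(C)(1)$.

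The fourfold $X'=X^{2/m}$ has multiplication by a totally indefinite quaternion algebra $\Delta'$ over the centre $F$ of $\End^0(X)$. For any $K$ with $FK\subset\Delta'$, the $K$-eigenspaces of $H^1(X')$ are isomorphic to $W_4$. So it is enough to apply Proposition \ref{prop:four} to $X'$.

Write the slopes of $W_4$ as $\frac12\pm a$ and $\frac12\pm b$, with $a\ge b\ge0$. The slopes of $Y$ force $a+b\le\frac12$. Integrality for $X$ then leaves $(a,b)=(\frac12,0)$ or $(\frac14,\frac14)$.

\emph{$Y$ is in row $(\SO_5)$.} The second possibility gives three roots of slope $1/2$, contradicting (M4). So Proposition \ref{prop:four}(a) applies, for any $K\subset\Delta'$ inert at $p$.

\emph{$Y$ is in row $(\SO_4)$.} If $(a,b)=(\frac12,0)$, the decomposition group cannot exchange $\sigma$ and $\tau$, so $p$ splits in $F$. We can again choose $K$ inert at $p$ and apply (a).

If $(a,b)=(\frac14,\frac14)$, then $m=2$. The algebra $\Delta'\otimes\bQ_p$ acts faithfully on the simple $p$-divisible group of slope $1/4$, so it is a division algebra. Hence $\Cor\Delta'$ is ramified at $p$. By \cite[Theorem 7.1(a)]{BJ}, a simple non-CM fourfold lifts up to isogeny with its full endomorphism algebra. On such a lift of $X$, any $K$ with $FK\subset\Delta'$ has signature $(2,2)$. By \eqref{eq:cor}, the determinant $\delta$ satisfies $(K,\delta)=\Cor\Delta'$. So Proposition \ref{prop:four}(b) applies.
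\end{proof}

\subsection{The Tate conjecture}
\begin{proof}[Proof of Theorem \ref{thm:A}]
We may replace $A$ by any abelian variety whose motive generates a category containing $h^1(A)$. Discard repeated factors. If some factors occur as $Y$ in Proposition \ref{prop:link}, discard them and adjoin $C$. This creates no obstructed pair. Now each simple ideal of $\fd$ acts on only one simple factor, so $D=\prod_XD(X)$.

Consider the characters of $M$ given by the Tate twist and by $\det W_\sigma(X)$, for all simple factors $X$, including the CM ones. By (M1), Proposition \ref{prop:table} and Theorem \ref{thm:Mum}, their common kernel is $D$. So $M/D$ is diagonalizable, and these characters generate its character group. It remains to show that a character $\chi$ of $M$ that is trivial on $G$ is trivial. By \eqref{eq:const}, it is enough to show that $\chi$ is constant.

The character $\det W_\sigma(X)$ is constant if $X$ is CM or is in row (Sp) or (Mum). By Proposition \ref{prop:det}, it is constant in rows $(\SO_g)$ and $(\mathrm U_g)$, except possibly for the fivefolds $X$ described in (O2). In row $(\SO_g)$ we use any $K\subset\End^0(X)$. Its two eigenspaces are isomorphic, so the signature $(1,4)$ cannot occur.

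Thus $\chi=\chi_0\prod_X\chi_X$, where $\chi_0$ is constant. Here $X$ runs over those fivefolds and the factors in row (Q), and $\chi_X$ is a monomial in the characters $\det W_\sigma(X)$.

Let $\Lambda$ be the quotient of $X^*(T)_\bQ$ by the line of the Tate twist. For each simple factor $Y$, let $\Lambda_Y\subset\Lambda$ be the span of the characters $\det W_\sigma(Y)$. It is a quotient of the permutation representation on the embeddings of the centre of $\End^0(Y)$, and complex conjugation acts on it by $-1$. As (O1) and (O2) do not occur, $\Lambda_X$ has no irreducible constituent in common with any $\Lambda_Y$, $Y\ne X$. Therefore each $\chi_X$ vanishes in $\Lambda$.

If $X$ is a fivefold, then $\det W(X)$ has slope $1$ or $4$, so it is nonzero in $\Lambda$. Hence $\chi_X$ is a power of the Tate twist.

If $X$ is in row (Q), put $d_\sigma=\det W_\sigma(1)$. Up to a twist, $\chi_X=d_\sigma^id_\tau^j$. The character $d_\sigma$ is nontrivial on $G$, because $W_\sigma\not\simeq W_{\bar\sigma}$. So if $(i,j)\neq(0,0)$, the rational character group of the norm-one torus of $\End^0(X)$ is reducible. Then $\End^0(X)$ is biquadratic and $i=\pm j$. Up to a twist, $d_\sigma d_\tau^{\pm1}$ are the determinants for the two imaginary quadratic subfields. They are constant by Proposition \ref{prop:det}.

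So $\chi$ is constant, and $G=M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
Part (1) is immediate. In (2), the only possible obstructed pair consists of $X$ in row (Q) and an ordinary elliptic curve $Y$ with CM by a field $K\subset\End^0(X)$. Choose $\sigma$ and $\tau$ to agree on $K$.

A character trivial on $G$ has the form $d_\sigma^id_\tau^j\epsilon^k$, where $\epsilon$ is the ratio of the two characters of $Y$. It is constant if $i+j$ is even. Suppose that $i+j$ is odd. Projecting to the eigenspace of the other imaginary quadratic subfield gives $d_\sigma=d_\tau$ on $G$. Then $\nu(d_\sigma)\ne0$ by (M3), and $2\nu(d_\sigma)\in\bZ$ by (M4). Also $\nu(d_\sigma)\ne\pm1$, since $W_\sigma$ and $W_\tau$ are not both isoclinic. So $\nu(d_\sigma^id_\tau^j)\notin\bZ$, whereas $\nu(\epsilon)=\pm1$. This is a contradiction.
\end{proof}

\subsection{Sixfolds}
\begin{proof}[Proof of Theorem \ref{thm:B}]
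Simple sixfolds outside (a) are covered by Theorem \ref{thm:input} and Proposition \ref{prop:six}. By Theorem \ref{thm:A}, we may assume that $A$ contains an obstructed pair, which is of type (O1) or (O2).

In case (O2), $A\sim X\times Y$ with $Y$ an elliptic curve. The $\SL_5$-invariants in $H^*(X)$ are spanned by the powers of the polarization and by two lines in $H^5(X)$, of slopes $1$ and $4$. The tensor products of these lines with $H^1(Y)$ have no slope equal to $3$. So all Tate classes are generated by divisors.

In case (O1), $A\sim X\times Y$, where $X$ is in row (Q) and $Y$ is a non-CM surface, possibly not simple. We show that the Tate classes on $A$ are spanned by products of Tate classes on $X$ and on $Y$. This suffices by Theorem \ref{thm:A}.

Suppose first that $D=D(X)\times D(Y)$. Since $-1\in D(X)$, only even degrees contribute. The $D(Y)$-invariants in $H^{\rm even}(Y)$ are generated by divisors, so the claim follows.

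Otherwise, $Y$ has real multiplication and shares $\SL_2^2$ with $X$. As $Y$ is not supersingular, one of its constituents has slopes $0$ and $1$. The same then holds for some $W_\sigma(X)$, so $\nu(d_\sigma)=0$. A relation $d_\tau=d_\sigma^{\pm1}$ on $G$ would make $d_\sigma$ trivial, by (M3). So $d_\sigma$ and $d_\tau$ are independent. Hence $G$ contains the full norm-one torus of $\End^0(X)$, acting trivially on $Y$.

The centre of $\SL_2^2$ acts trivially on the invariants of this torus in $H^*(X)$. So only the part of $H^*(Y)$ fixed by this centre contributes to Tate classes. That part is generated by divisors, and the claim follows.
\end{proof}

\end{document}
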